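# A new family of 13-dimensional closed positively curved manifolds

Claude

*Autonomous unpublished manuscript*

## 1. Introduction and main results

We construct metrics of positive sectional curvature on a four-parameter family of Bazaikin spaces that lies outside the range of the known constructions.

For $\bar p=(p_1,\dots,p_5)\in\mathbb Z^5$, let $M_{\bar p}$ be the quotient of $U(5)$ by the action
$$X\mapsto \operatorname{diag}(z_1^{p_1},\dots,z_1^{p_5})\,X\,\operatorname{diag}(\bar z_2A^*,1),\qquad z_1,z_2\in S^1,\ A\in Sp(2).$$
Bazaikin [Ba] showed that $M_{\bar p}$ is a closed simply connected 13-manifold if
$$\gcd\bigl(p_{\pi(1)}+p_{\pi(2)}-p_{\pi(3)}-p_{\pi(4)},\ p_{\pi(5)}\bigr)=1\quad\text{for all }\pi\in S_5. \tag{1}$$
By [FZ, §1], it is diffeomorphic to
$$B_q=\operatorname{diag}(z^{q_1},\dots,z^{q_6})\backslash SU(6)/Sp(3),\qquad q_i=\Sigma-4p_i\ (i\le5),\quad q_6=-\Sigma, \tag{2}$$
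where $\Sigma=p_1+\dots+p_5$. The *weights* $q_i$ are odd and sum to zero. Any such quotient $B_q$ by an effectively free circle action is called a *Bazaikin space*.

The earlier results on simply connected examples are as follows.

1) Besides the rank one symmetric spaces, there are positively curved homogeneous spaces and biquotients in dimensions 6, 7, 12, 13 and 24, due to Berger, Wallach, Aloff–Wallach, Eschenburg and Bazaikin (see [FZ] for references).

2) Bazaikin [Ba] proved that $M_{\bar p}$ is positively curved under three systems of inequalities, which together amount to $q_1,\dots,q_5>0$. Ziller and Dearricott–Eschenburg (see [DE], [FZ]) found the exact range of his metrics. One of them is positively curved if and only if, after permuting the weights and changing their common sign,
$$q_i+q_j>0\quad\text{for }1\le i<j\le5. \tag{3}$$
We call these Bazaikin spaces *classical*.

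3) Outside (3), weaker properties have been obtained. Kerin [K] found almost positive curvature on one further space. DeVito and Sherman [DS] proved that all but one have a nonnegatively curved metric with a point of positive curvature. DeVito and Flores [DF] showed that the cohomogeneity two Wilking metrics on the spaces with $q_1=q_2\ne q_3=q_4=q_5$ are not even almost positively curved.

4) Many new examples appeared in 2026, among them $S^2\times S^2$ [BH], $S^2\times S^3$ [GFL] and the 7-manifolds $P_k$, $Q_k$ [GQT]. In dimension 13 there are the exotic spheres [CDN] and $S^6\times S^7$ [S].

As far as we know, no Bazaikin space outside (3) has been shown to have positive curvature. Our result is the following.

**Main Theorem.** *Let $n,a,b,c$ be positive integers such that $a,b,c$ satisfy the strict triangle inequalities, and let*
$$\bar p=(n,n,-a,-b,-c)$$
*satisfy (1). Then:*

*1) $M_{\bar p}$ admits a metric of positive sectional curvature, although its weights do not satisfy (3);*

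*2) for fixed $a,b,c$ and all sufficiently large such $n$, the space $M_{\bar p}$ is not homeomorphic to a classical Bazaikin space;*

*3) for $a=b=c=1$, condition (1) holds for every $n\ge1$ and $H^6(M_{\bar p})=\mathbb Z_{6n+1}$. None of these spaces is homeomorphic to a classical one, and the space with $n=1$ is not homotopy equivalent to a classical one.*

**Remarks.** In terms of weights, we prove that *$B_q$ admits positive curvature whenever the largest $|q_i|$ is attained exactly twice, by two equal weights* (Theorem 1). Under (3) it is attained only once. The smallest new example has $q=(-5,-5,3,3,3,1)$. The spaces in 3) are among those studied in [DF].

The family really has four parameters: the hypotheses hold for a positive proportion of all quadruples $(n,a,b,c)$ (Lemma 9).

One would like to know that (1) alone implies positive curvature. We do not prove this. Our metrics are not invariant under the maximal torus of $SU(6)$, and the equality $p_1=p_2$ is what allows them to descend to $M_{\bar p}$.

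The proof uses Cheeger deformations [C]. Following Wilking [W], we deform along a group that contains the circle in (2) but need not commute with it. Lemma 2 is a version of a criterion of Ge, Qian and Tuschmann [GQT, Lemma 3.1], which rests on Müter's formula [Z]; the role of isotropy in that formula was studied in [CSS]. Removing flat planes by a perturbation whose first variation vanishes on them is a strategy also used in [BH] and [GFL]. The new ingredients are the perturbation (5) and the use of isotropy to confine the critical planes to totally geodesic submanifolds on which that first variation vanishes identically.

The metrics are defined in Section 2. Their curvature is studied in Section 3, and the topology of the spaces in Section 4.

## 2. Construction of the metrics

### 2.1. Riemannian submersions and dual metrics

We describe a Riemannian metric by its dual quadratic form $H$ on covectors, and write $H(\xi,\eta)$ for the associated bilinear form. Let $\xi^\sharp$ be the vector dual to $\xi$, and put
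$$\kappa_H(\xi,\eta)=\langle R(\xi^\sharp,\eta^\sharp)\eta^\sharp,\xi^\sharp\rangle .$$
The horizontal vectors of a Riemannian submersion are dual to the covectors that vanish on its fibres. This condition on covectors does not depend on the metric.

Let a compact Lie group $L$ act isometrically on a closed manifold $(M,H)$. Write $Z^*$ for the Killing field of $Z\in\mathfrak l$, and define $\mu:T^*M\to\mathfrak l^*$ by $\mu\xi(Z)=\xi(Z^*)$. Let $F$ be a positive definite quadratic form on $\mathfrak l^*$, regarded also as a right-invariant metric on $L$.

**Lemma 1.** $\ \kappa_{H+F\circ\mu}(\xi,\eta)\ge\kappa_H(\xi,\eta)+\kappa_F(\mu\xi,\mu\eta)$.

**Proof.** The map $M\times L\to M$, $(x,l)\mapsto lx$, is the quotient by the free isometric action $k(x,l)=(kx,lk^{-1})$. At $(x,e)$ it pulls $\xi$ back to $(\xi,\mu\xi)$. So the quotient metric is $H+F\circ\mu$, and O'Neill's formula [ON] gives the inequality. ∎

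**Lemma 2.** *Let $F$ be $\operatorname{Ad}$-invariant, and use it to identify $\mathfrak l^*$ with $\mathfrak l$. Let $V$ be a vector field on $M$. Suppose that $\kappa_H(\xi,\eta)>0$ for all independent $\xi,\eta\in T_x^*M$ that vanish on $V$ and satisfy*

*(i) $[\mu\xi,\mu\eta]=0$;*

*(ii) $H(Z\cdot\xi,\eta)=0$ for all $Z$ in the isotropy algebra $\mathfrak l_x$, where the dot denotes the isotropy representation.*

*Then, for large $t$, we have $\kappa_{H+tF\circ\mu}(\xi,\eta)>0$ for all independent $\xi,\eta$ that vanish on $V$.*

**Proof.** Put $C=[\mu\xi,\mu\eta]$. In the submersion of Lemma 1, with $tF$ in place of $F$, bound the O'Neill term from below by its component along the vertical field generated by $Z\ne0$. This gives
$$\kappa_{H+tF\circ\mu}(\xi,\eta)\ge\kappa_H(\xi,\eta)+\frac{t^3}{4}|C|^2+\frac34\,\frac{\bigl(2\langle\nabla_{\xi^\sharp}Z^*,\eta^\sharp\rangle\pm t\langle C,Z\rangle\bigr)^2}{|Z^*|^2+|Z|^2/t}; \tag{4}$$
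compare [GQT, (3.2)].

Suppose that the left side is nonpositive for $t_m\to\infty$ and $H$-orthonormal pairs $\xi_m,\eta_m$ vanishing on $V$. We may assume that these converge to a pair $\xi,\eta$ at a point $x$. Then $\kappa_H(\xi,\eta)\le0$, and the last two terms of (4) stay bounded. Hence $t_mC_m\to0$, which gives (i).

For $Z\in\mathfrak l_x$ the denominator in (4) tends to zero, so the numerator does too. Thus $\langle\nabla_{\xi^\sharp}Z^*,\eta^\sharp\rangle=0$. At a zero of $Z^*$, the operator $\nabla Z^*$ is the isotropy action up to sign, so this is (ii). We have contradicted the hypothesis. ∎

### 2.2. The space $SU(6)/Sp(3)$

Realize $N=SU(6)/Sp(3)$ as the set of skew-symmetric unitary matrices of Pfaffian 1, with the action $g\cdot x=gxg^T$. A point $x$ defines an antiunitary map $jv=x\bar v$ of $\mathbb C^6$ with $j^2=-1$. Our Hermitian product is linear in the first argument, and $\ominus$ denotes an orthogonal complement within a subspace.

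We represent elements of $\mathfrak{su}(6)$ by traceless Hermitian matrices $A$, and write $A^*$ for the vector field of the flow $e^{iuA}$. Then $T_x^*N$ is the space of traceless Hermitian matrices $\xi$ that commute with $j$, and
$$\xi(A^*)=\operatorname{tr}(A\xi).$$
The group acts on these matrices by conjugation. The symmetric metric is $\operatorname{tr}\xi^2$. Its curvature is nonnegative and vanishes exactly on commuting pairs.

Let $\xi$ be any Hermitian matrix commuting with $j$, for instance the identity. We use two elementary facts.

* The form $(v,w)\mapsto\langle\xi v,jw\rangle$ is complex bilinear and skew-symmetric.
* If $E$ is a $j$-invariant complex plane, then the compression of $\xi$ to $E$ is scalar, and the group $SU(E)$ fixes $x$.

Split $\mathbb C^6=\mathbb C^2\oplus\mathbb C^4$, where $\mathbb C^2=\operatorname{span}(e_1,e_2)$. Let $\xi'$ and $\xi''$ be the diagonal blocks of $\xi$. For an orthonormal basis $v_1,v_2$ of $\mathbb C^2$, put
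$$z(x)=|\langle v_1,jv_2\rangle|,\qquad \gamma(\xi)=\operatorname{Re}\bigl(\langle\xi v_1,jv_2\rangle\,\overline{\langle v_1,jv_2\rangle}\bigr).$$
By skew-symmetry, neither depends on the basis. So both are invariant under $S(U(2)\times U(4))$. The function $\gamma$ is smooth on $T^*N$ and linear on each fibre.

For $v\in\mathbb C^2$, the component of $jv$ in $\mathbb C^2$ has length $z(x)|v|$. If $z(x)<1$, then
$$\Phi=(\mathbb C^2+j\mathbb C^2)^\perp$$
is a $j$-invariant plane in $\mathbb C^4$.

### 2.3. The metrics

Let $\tau_1,\tau_2,\tau_3$ be the Pauli matrices on $\mathbb C^2$, extended by zero, with $\tau_3=\operatorname{diag}(1,-1,0,0,0,0)$. Put $\sigma_k(\xi)=\operatorname{tr}(\tau_k\xi)$. Let $\hat\xi$ be the matrix $\xi$ with its first row and column deleted. For small $\delta$ and $\varepsilon$, the form
$$H_{\delta,\varepsilon}(\xi)=\operatorname{tr}\xi^2+5\sigma_1^2+5\sigma_2^2+4\sigma_3^2+\delta\operatorname{tr}\hat\xi^{\,2}+2\varepsilon\,\sigma_1\gamma \tag{5}$$
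is a metric on $N$. Denote its curvature by $\kappa_{\delta,\varepsilon}$. It is invariant under
$$G=\{\operatorname{diag}(w,w,A)\in SU(6):\ w\in S^1,\ A\in U(4)\}.$$

The Lie algebra of $G$ is isomorphic to $\mathfrak u(4)$, and the map $\mu$ of $G$ can be identified with $\xi\mapsto\xi''$. Our final metric is the Cheeger deformation
$$H_{\delta,\varepsilon}+t\operatorname{tr}(\xi'')^2,\qquad t\gg1. \tag{6}$$
If $q_1=q_2$, the circle in (2) lies in $G$, so (6) descends to $B_q$.

## 3. Curvature of the spaces $M_{\bar p}$

In this section $Q=\operatorname{diag}(q_1,\dots,q_6)$ is traceless and
$$q_1=q_2=-s<0,\qquad q_3,q_4,q_5,q_6<s. \tag{7}$$
Since $q_3+\dots+q_6=2s$, it follows that
$$q_k+q_l>0\quad\text{for }3\le k<l\le6. \tag{8}$$
A covector $\xi$ is *horizontal* if $\operatorname{tr}(Q\xi)=0$. A *pair* means two independent covectors at one point of $N$.

**Lemma 3.** *The metric $H_{0,0}$ has nonnegative curvature. Let $\xi,\eta$ be a horizontal pair with $\kappa_{0,0}(\xi,\eta)=0$ and $[\xi'',\eta'']=0$. Then there is an orthogonal decomposition $\mathbb C^6=E_1\oplus E_2\oplus E_3$ into $j$-invariant planes, with projections $P_k$, such that*
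$$\operatorname{span}(1,\xi,\eta)=\operatorname{span}(P_1,P_2,P_3).$$
*Moreover, $\mathbb C^2$ has an orthonormal basis $v_1,v_2$ with*
$$P_3v_1=P_2v_2=0,\qquad P_1v_1\perp P_1v_2,$$
*such that $\alpha=|P_1v_1|^2$ and $\beta=|P_1v_2|^2$ lie in $(0,1)$.*

**Proof.** The form $5\sigma_1^2+5\sigma_2^2+4\sigma_3^2$ defines a Berger metric on $SU(2)$, in which the squared length of the Hopf fibres is multiplied by $5/4$. Since $5/4<4/3$, this metric is positively curved. By Lemma 1, $\kappa_{0,0}\ge0$, and equality forces $[\xi,\eta]=0$ and $[\xi',\eta']=0$.

The joint eigenspaces of $\xi,\eta$ are $j$-invariant, hence of even dimension. There are at least three of them, because $1,\xi,\eta$ are independent. This gives the planes $E_k$. The blocks $P_k'$ commute with each other, as do the blocks $P_k''$. Also $\operatorname{tr}(QP_k)=0$ for each $k$.

Let $v_1,v_2$ be an orthonormal basis diagonalizing all the $P_k'$. Then the spaces $L_i=\operatorname{span}(P_1v_i,P_2v_i,P_3v_i)$, $i=1,2$, are orthogonal.

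We claim that each $v_i$ is annihilated by some $P_k$. Let $b_k$ be the component of $P_kv_i$ in $\mathbb C^4$. Since $P_1P_2=P_2P_1=0$, on $L_i\cap\mathbb C^4$ we have
$$P_1''P_2''=-b_1\bar b_2^{\,T},\qquad P_2''P_1''=-b_2\bar b_1^{\,T}.$$
These operators are equal, so $b_1$ and $b_2$ are dependent. Hence $\dim L_i\le2$. The three vectors $P_kv_i$ are mutually orthogonal, so one of them is zero.

No $P_k$ annihilates both $v_1$ and $v_2$. Otherwise $E_k\subset\mathbb C^4$, and (8) would give $\operatorname{tr}(QP_k)>0$.

No $v_i$ is annihilated by two of the projections. Otherwise $v_i\in E_k$ for some $k$. For a unit vector $w\in E_k\ominus v_i$, (7) would then give $\operatorname{tr}(QP_k)=-s+\langle Qw,w\rangle<0$.

Renumbering the planes $E_k$ completes the proof. ∎

Call a pair *special* if it satisfies the conclusion of Lemma 3. For a special pair,
$$z(x)=|\langle P_1v_1,jP_1v_2\rangle|=\sqrt{\alpha\beta}<1,$$
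because $P_1v_1$ and $jP_1v_2$ span the same line of $E_1$. The common eigenvectors of $P_2''$ and $P_3''$ are
$$w_1\in L_1\ominus v_1,\quad w_2\in E_3\ominus P_3v_2,\quad w_3\in L_2\ominus v_2,\quad w_4\in E_2\ominus P_2v_1. \tag{9}$$
Their joint eigenvalues are $(\alpha,0)$, $(0,1)$, $(0,\beta)$ and $(1,0)$, respectively. These are the vertices of a strictly convex quadrilateral. One diagonal joins the first two, and the other joins the last two.

**Lemma 4.** *Let $\xi,\eta$ be sufficiently close to a special pair, and let $[\xi'',\eta'']=0$. Then there is an orthogonal decomposition $\mathbb C^6=W_1\oplus W_2$, preserved by $\xi$ and $\eta$, with $jW_1=W_2$. There are orthonormal bases $v_1,v_2$ of $\mathbb C^2$ and $f_1,f_2$ of $\Phi$ such that $v_k,f_k\in W_k$ and*
$$\Delta(\xi,\eta):=\langle\xi v_1,f_1\rangle\overline{\langle\eta v_2,f_2\rangle}-\langle\eta v_1,f_1\rangle\overline{\langle\xi v_2,f_2\rangle}\ne0 .$$
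*The lines $\mathbb Cv_k$ depend continuously on the pair. At the special pair they are the lines of Lemma 3.*

**Proof.** Near the special pair we still have $z(x)<1$, and the joint eigenvalues $(\lambda_k,\lambda_k')$ of $\xi'',\eta''$ still form a strictly convex quadrilateral. Let $w_1,\dots,w_4$ be the common unit eigenvectors, numbered as in (9). Put
$$U_1=\operatorname{span}(w_1,w_2),\qquad U_2=\operatorname{span}(w_3,w_4).$$

Let $t_k$ be the projection of $w_k$ to $\Phi$, and let $R_k$ be the traceless part of the operator $t_k\bar t_k^{\,T}$ on $\Phi$. The compressions of $1,\xi,\eta$ to $\Phi$ are scalar, so
$$\sum R_k=\sum\lambda_kR_k=\sum\lambda_k'R_k=0.$$
Up to scale, the four vertices satisfy a unique affine relation. Its coefficients satisfy $c_1,c_2>0>c_3,c_4$. Therefore $R_k=c_kR$ for a single traceless Hermitian operator $R$, and $R\ne0$ because not all $t_k$ vanish.

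Let $f_1$ and $f_2$ be unit eigenvectors for the positive and the negative eigenvalue of $R$. Then $t_1,t_2\in\mathbb Cf_1$ and $t_3,t_4\in\mathbb Cf_2$. Hence $f_1\in U_1$ and $f_2\in U_2$.

Choose unit vectors $g_k\in U_k\ominus f_k$. The map that sends $v\in\mathbb C^2$ to the component of $jv$ in $\mathbb C^4$ is an antilinear similarity onto $\mathbb C^4\ominus\Phi=\operatorname{span}(g_1,g_2)$. So $\mathbb C^2$ has an orthonormal basis $v_1,v_2$ with $jv_k\perp g_k$. Put $W_k=\mathbb Cv_k\oplus U_k$. The skew form $\langle v,jw\rangle$ vanishes on the basis $v_1,g_1,f_1$ of $W_1$. Thus $jW_1=W_2$.

Now consider the skew form $\langle\xi v,jw\rangle$ on the three-dimensional space $W_1$. It vanishes for $v\in U_1$ and $w\in jU_2$, because $\xi''$ preserves $U_1$. The planes $U_1=W_1\ominus v_1$ and $jU_2=W_1\ominus jv_2$ are distinct, since $z(x)<1$. A skew form on $\mathbb C^3$ for which two distinct planes are orthogonal to each other is zero. So $\xi$ preserves $W_1$ and $W_2$, and the same holds for $\eta$.

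All these lines depend continuously on the pair. At the special pair the new basis $v_1,v_2$ diagonalizes $P_2'$, whose eigenvalues $1-\alpha$ and $0$ are distinct. So it agrees with the basis of Lemma 3 up to phases and order, and we number it accordingly.

It remains to check that $\Delta\ne0$ at the special pair. There $\Delta(\xi,\eta)$ is a nonzero real multiple of
$$\Delta(P_2,P_3)=\langle P_2v_1,f_1\rangle\overline{\langle P_3v_2,f_2\rangle}.$$
If the first factor vanished, then $P_2v_1\in W_1$ would lie in $\Phi^\perp$. The space $\Phi^\perp$ is $j$-invariant and contains $v_1$ and $v_2$. It would therefore contain, in turn, $E_2$, $P_1v_1$, $E_1$, $P_3v_2$ and $E_3$. This is impossible. The second factor is treated in the same way. ∎

Call a pair *split* if it preserves an orthogonal decomposition $\mathbb C^6=W_1\oplus W_2$ with $jW_1=W_2$, $e_1\in W_1$ and $e_2\in W_2$.

**Lemma 5.** *Let $\xi,\eta$ be as in Lemma 4, and let $\delta>0$. Suppose that the pair satisfies condition (ii) of Lemma 2 for the group $G$ and the metric $H_{\delta,\varepsilon}$. Then the lines $\mathbb Cv_1,\mathbb Cv_2$ are the coordinate axes of $\mathbb C^2$. In particular, the pair is split.*

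**Proof.** For $\omega\in\mathbb C$, define a Hermitian matrix $Z$ by
$$iZf_1=\omega f_2,\qquad iZf_2=-\bar\omega f_1,\qquad Z|_{\Phi^\perp}=0.$$
It belongs to the isotropy algebra of $G$ at $x$, and $\dot\xi=Z\cdot\xi=i[Z,\xi]$.

The functions $\sigma_k$ and $\gamma$ are $G$-invariant, so they vanish on $\dot\xi$. The matrix $\dot\xi$ interchanges $W_1$ and $W_2$, while $\eta$ preserves them. Hence $\operatorname{tr}(\dot\xi\eta)=\operatorname{tr}(\dot\xi''\eta'')=0$. Since also $\dot\xi'=0$, only the off-diagonal part of the $\delta$-term of (5) contributes. Writing $e_2=d_1v_1+d_2v_2$, we get
$$H_{\delta,\varepsilon}(\dot\xi,\eta)=2\delta\operatorname{Re}\langle iZ\xi e_2,\eta e_2\rangle=2\delta\operatorname{Re}\bigl(\omega\,d_1\bar d_2\,\Delta(\xi,\eta)\bigr).$$
This vanishes for every $\omega$, and $\Delta\ne0$. Therefore $d_1d_2=0$. ∎

**Lemma 6.** *If $\xi,\eta$ is split and $\delta\ge0$, then*
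$$\kappa_{\delta,0}(\xi,\eta)\ge0,\qquad \kappa_{\delta,\varepsilon}(\xi,\eta)=\kappa_{\delta,-\varepsilon}(\xi,\eta).$$

**Proof.** Let $h$ act as $i$ on $W_1$ and as $-i$ on $W_2$. Then $h\in S(U(1)\times U(1)\times U(4))$, and $h$ commutes with $j,\xi,\eta$. So it fixes $x$ and the pair. It changes the signs of $\sigma_1$ and $\sigma_2$, and preserves $\sigma_3$, $\gamma$ and $\operatorname{tr}\hat\xi^2$. Thus it carries $H_{\delta,\varepsilon}$ to $H_{\delta,-\varepsilon}$, which proves the equality.

Let $Y$ be the component through $x$ of the fixed set of $h$. For any $h$-invariant metric, $Y$ is totally geodesic. The dual form of the induced metric on $Y$ is the restriction to the $h$-fixed covectors. On these covectors $\sigma_1=\sigma_2=0$. Hence $H_{\delta,0}$ induces the same metric on $Y$ as the $h$-invariant metric
$$\operatorname{tr}\xi^2+\delta\operatorname{tr}\hat\xi^{\,2}+4\sigma_3^2 .$$
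The latter has nonnegative curvature, by Lemma 1 applied first to $S(U(1)\times U(5))$ and then to the circle $e^{iu\tau_3}$. ∎

The next lemma is the source of positivity. It is here that the inequality $5>4$ between the coefficients in (5) is used.

**Lemma 7.** *For a special pair with $v_1=e_1$ and $v_2=e_2$, there is $C>0$ such that $\kappa_{0,\varepsilon}(\xi,\eta)\ge C\varepsilon^2$ for all small $|\varepsilon|$.*

**Proof.** Changing the basis of the plane, we take
$$\xi=2P_1-P_2-P_3,\qquad \eta=P_2-P_3.$$
Since $P_3e_1=P_2e_2=0$, we have $\gamma(P_2)=\gamma(P_3)=0$ and $\gamma(P_1)=z(x)^2$. Thus $\sigma_1$ and $\sigma_2$ vanish on both covectors, and
$$\gamma(\xi)=2\alpha\beta,\qquad\gamma(\eta)=0,\qquad \lambda:=\sigma_3(\eta)=2-\alpha-\beta>0.$$
Write $H=H_{0,\varepsilon}$.

*Step 1: the dual vectors.* Let $\mathfrak t$ be the space of Hermitian matrices that are scalar on $\mathbb C^2$ and diagonal in the basis (9) of $\mathbb C^4$. Its traceless elements commute with each other and belong to the Lie algebra of $G$. Let $\mathfrak s$ be the space of Hermitian matrices that preserve each $E_k$ and are traceless on it. Its elements generate flows that fix $x$, $\xi$ and $\eta$.

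The matrices $1,P_2,P_3,\tau_3$ lie in $\mathfrak t+\mathfrak s$. Indeed, modulo $\mathfrak s$, the projections $P_2$ and $P_3$ are twice the projections onto $\mathbb Cw_4$ and $\mathbb Cw_2$. The matrix $\rho$ equal to $1$ on $W_1$ and $-1$ on $W_2$ commutes with the $P_k$ and anticommutes with $j$. So $\rho\in\mathfrak s$, while $\rho-\tau_3\in\mathfrak t$.

We can therefore write
$$\eta+4\sigma_3(\eta)\tau_3=A+Z,\qquad \xi+4\sigma_3(\xi)\tau_3=B+\tilde Z,$$
with traceless $A,B\in\mathfrak t$ and $Z,\tilde Z\in\mathfrak s$. By (5),
$$\eta^\sharp=A^*(x),\qquad \xi^\sharp=B^*(x)+\theta\,\tau_1^*(x),\qquad \theta=2\alpha\beta\varepsilon. \tag{10}$$

*Step 2: a critical point.* The squared length of the Killing field $A^*$ is
$$\varphi(y)=\max_{\zeta\in T_y^*N}\Psi(\zeta),\qquad \Psi(\zeta)=2\operatorname{tr}(A\zeta)-H(\zeta).$$
At $y=x$ the maximum is attained at $\eta$.

The functions $\sigma_1,\sigma_2,\gamma$ vanish at $\eta$. Hence the differential of $\Psi$ on $T^*N$ at $\eta$ equals that of $-2\operatorname{tr}(Z\zeta)$. The function $\operatorname{tr}(Z\zeta)$ is the Hamiltonian of the flow $e^{iuZ}$ on $T^*N$. This flow fixes the point $(x,\eta)$, so the differential is zero. It follows that $x$ is a critical point of $\varphi$.

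*Step 3: the Hessian.* Put $T_u=e^{iu\tau_1}$. This matrix commutes with $A$ and preserves $H+\sigma_3^2$. It transforms $\sigma_3$ into $\sigma_3\cos2u\pm\sigma_2\sin2u$. Therefore
$$\varphi(T_u\cdot x)=\max_{\zeta\in T_x^*N}\Bigl(\Psi(\zeta)\pm\sigma_2\sigma_3\sin4u+(\sigma_2^2-\sigma_3^2)\sin^22u\Bigr).$$
The maximum is attained at $\zeta=\eta+\chi$ with $\chi=O(u)$. We have $\Psi(\eta+\chi)=\varphi(x)-H(\chi)$, and $H(\chi)\ge4\sigma_2(\chi)^2$ for small $|\varepsilon|$. Thus
$$\begin{aligned}\varphi(T_u\cdot x)-\varphi(x)&\le-4\sigma_2(\chi)^2\pm4u\lambda\sigma_2(\chi)-4\lambda^2u^2+O(u^3)\\&\le-3\lambda^2u^2+O(u^3).\end{aligned}$$

By (10), the curve $u\mapsto e^{iuB}T_{\theta u}\cdot x$ has initial velocity $\xi^\sharp$. The isometries $e^{iuB}$ commute with $A$, so they preserve $\varphi$. Since $x$ is critical, we conclude that
$$\tfrac12\operatorname{Hess}\varphi(\xi^\sharp,\xi^\sharp)\le-3\lambda^2\theta^2.$$
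The standard identity for the length of a Killing field now gives
$$\kappa_{0,\varepsilon}(\xi,\eta)=|\nabla_{\xi^\sharp}A^*|^2-\tfrac12\operatorname{Hess}\varphi(\xi^\sharp,\xi^\sharp)\ge12\lambda^2\alpha^2\beta^2\varepsilon^2 .\qquad∎$$

**Theorem 1.** *Let $B_q$ be a Bazaikin space whose weights satisfy (7). If $\delta,\varepsilon>0$ are sufficiently small and $t$ is then sufficiently large, the metric (6) induces a metric of positive sectional curvature on $B_q$.*

**Proof.** We claim that, for all sufficiently small $\delta,\varepsilon>0$, the metric $H_{\delta,\varepsilon}$ satisfies the hypothesis of Lemma 2 with $L=G$ and $V=Q^*$.

Suppose not. Then there are positive $\delta_m,\varepsilon_m\to0$ and horizontal pairs $\pi_m=(\xi_m,\eta_m)$ such that
$$[\xi_m'',\eta_m'']=0,\qquad \kappa_{\delta_m,\varepsilon_m}(\pi_m)\le0,$$
and condition (ii) holds for $H_{\delta_m,\varepsilon_m}$. These conditions depend only on the plane spanned by the pair. So we may take the pairs orthonormal for the trace form and assume that they converge to a pair $\pi$. By Lemma 3, $\kappa_{0,0}(\pi)=0$ and $\pi$ is special.

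By Lemmas 4 and 5, for large $m$ the pair $\pi_m$ is split and its lines $\mathbb Cv_k$ are the coordinate axes. By continuity, the lines $\mathbb Cv_k$ of $\pi$ are also the coordinate axes. After interchanging $E_2$ and $E_3$ if necessary, Lemma 7 applies to $\pi$. It gives
$$\partial_\varepsilon^2\kappa_{0,0}(\pi)>0.$$

The curvature is a smooth function of $\delta$, $\varepsilon$ and the pair. By Lemma 6, $\partial_\varepsilon\kappa_{\delta_m,0}(\pi_m)=0$. Taylor's formula therefore gives
$$\kappa_{\delta_m,\varepsilon_m}(\pi_m)=\kappa_{\delta_m,0}(\pi_m)+\tfrac12\varepsilon_m^2\,\partial_\varepsilon^2\kappa_{\delta_m,\varepsilon_m'}(\pi_m)$$
for some $\varepsilon_m'\in(0,\varepsilon_m)$. The first term is nonnegative by Lemma 6. The second is positive for large $m$. This contradiction proves the claim.

By Lemma 2, the metric (6) is positively curved on all horizontal planes when $t$ is large. O'Neill's formula for $N\to B_q$ completes the proof. ∎

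For $\bar p=(n,n,-a,-b,-c)$, put
$$(y_1,y_2,y_3,y_4)=(b+c-a,\ c+a-b,\ a+b-c,\ 2n),\qquad s=y_1+y_2+y_3+y_4.$$
Then (2) reads
$$q=(-s,\,-s,\ s-2y_1,\ s-2y_2,\ s-2y_3,\ s-2y_4). \tag{11}$$
Under the hypotheses of the Main Theorem all $y_k$ are positive, so (7) holds. By (7) and (8), any five of the weights include two with negative sum and two with positive sum. So (3) fails. This proves statement 1) of the Main Theorem.

## 4. Topology of the spaces $M_{\bar p}$

We use the following results of [Ba] and [FZ, Theorem B]. The group $H^6(B_q)$ is cyclic of order $r$. The first Pontryagin class is $\nu u^2$, where $u$ generates $H^2(B_q)=\mathbb Z$ and $u^2$ generates $H^4(B_q)=\mathbb Z$. Here
$$r=\frac1{24}\Bigl|\sum_{i=1}^6q_i^3\Bigr|,\qquad \nu=\frac12\sum_{i=1}^6q_i^2. \tag{12}$$
The number $r$ is a homotopy invariant. The number $\nu$ is a homeomorphism invariant, by the topological invariance of rational Pontryagin classes.

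**Lemma 8.** *Every classical Bazaikin space satisfies $\nu\le3r$ and $r\ne7$.*

**Proof.** Assume (3), and put $S=q_1+\dots+q_5=-q_6$. The weights are odd, so $q_i+q_j\ge2$ for $1\le i<j\le5$. Hence $S-q_i\ge4$ for $i\le5$. By (12),
$$24r-8\nu\ge\sum_{i=1}^5q_i(S+q_i)(S-q_i-4).$$
If all five weights are positive, every term is nonnegative.

Otherwise exactly one is negative, say $q_1$, and $q_i\ge|q_1|+2$ for $2\le i\le5$. Then $S+q_1\ge10$, and the sum is at least
$$|q_1|(S+q_1)\Bigl(\sum_{i=2}^5(S-q_i-4)-(S-q_1-4)\Bigr)=|q_1|(S+q_1)(2S+2q_1-12)>0.$$
Thus $\nu\le3r$.

If $r=7$, then $S^2\le2\nu\le42$. Since $S$ is odd and at least 5, we get $S=5$. Then $q_i\le1$ for $i\le 5$, so $q_1=\dots=q_5=1$. But these weights give $r=5$. ∎

**Theorem 2.** *Statements 2) and 3) of the Main Theorem hold.*

**Proof.** Substituting (11) into (12) gives
$$r=2n(y_1y_2+y_2y_3+y_3y_1)+y_1y_2y_3,\qquad \nu=s^2+2\sum_{k=1}^4y_k^2 .$$
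For fixed $a,b,c$, the number $r$ is linear in $n$, while $\nu\ge12n^2$. So $\nu>3r$ for large $n$, and Lemma 8 gives statement 2).

For $\bar p=(n,n,-a,-b,-c)$, condition (1) consists of the nine conditions
$$\gcd(n,\,a+b-c)=\gcd(c,\,a-b)=\gcd(c,\,2n+a+b)=1, \tag{13}$$
taken over the cyclic permutations of $a,b,c$. For $a=b=c=1$ they hold for every $n$, and
$$r=6n+1,\qquad\nu=12n^2+12n+15>3r .$$
For $n=1$ we have $r=7$. Lemma 8 now gives statement 3). ∎

The spaces in statement 3) have pairwise different homotopy types. Since $H^2=\mathbb Z$, they also differ from the other 13-dimensional examples listed in Section 1.

**Lemma 9.** *The quadruples $(n,a,b,c)$ that satisfy the hypotheses of the Main Theorem have positive lower density in $\mathbb N^4$.*

**Proof.** Consider the quadruples in $[R,3R/2]^4$ that are congruent to $(1,1,1,1)$ modulo $210$. They satisfy the strict triangle inequalities. Their number is $K^4+O(R^3)$, where $K=R/420$.

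A prime $\ell$ that violates (13) divides one of $n,a,b,c$, so $11\le\ell\le3R/2$. For each of the nine conditions, once two suitable variables are fixed, such a violation determines the other two modulo $\ell$. It therefore affects at most $(K+1)^2(K/\ell+1)^2$ quadruples. In total, at most
$$9K^4\sum_{\ell\ge11}\ell^{-2}+O(R^3\log R)\le\tfrac9{10}K^4+O(R^3\log R)$$
quadruples are excluded. ∎
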